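\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}_N}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ME}{\mbox{\it ME}}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{corollary}{\bf Corollary}
\newtheorem{proposition}{\bf Proposition}
\newtheorem{remark}{\bf Remark}

\title{On the extremal process of mixed spherical spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the landscape of the spherical mixed $p$-spin model within a bounded distance of its maximum energy. The energy needed to move from the maximizer to an overlap in a set $A$ is asymptotically exponential. Its rate is the mass of $A$ under the Parisi measure at zero temperature, and this rate governs the tail up to energies $o(N)$. We then show that the highest peaks converge to a Ruelle cascade. The results allow odd interactions, an external field and any level of replica symmetry breaking, and they require no genericity or perturbation.
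\end{abstract}

\section{Introduction and main results}

A smooth Gaussian function on a sphere of large dimension may have many peaks whose heights agree to leading order. This paper compares them on the scale of order one. How far below the maximum must one descend to find a point at a prescribed distance from the maximizer? What is the joint law of the heights and mutual distances of the highest peaks?

For mean-field spin glasses, the theory of replica symmetry breaking (RSB) predicts answers in terms of the order parameter at zero temperature; see \cite{MPV} and Franz-Parisi \cite{FP}. We prove these predictions for mixed spherical models.

Let $S_N=\{\sigma\in\mathbb R^N:|\sigma|^2=N\}$ and $R(x,y)=\la x,y\ra/N$. The Hamiltonian is
$$
H_N(\sigma)=\sum_{p\ge2}X_{N,p}(\sigma)+h\sum_{i=1}^N\sigma_i,\qquad
X_{N,p}(\sigma)=\frac{c_p^{1/2}}{N^{(p-1)/2}}\sum_{i_1,\ldots,i_p}g_{i_1,\ldots,i_p}\sigma_{i_1}\cdots\sigma_{i_p},
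$$
where the $g$'s are independent standard Gaussians, $h\geq 0$, $c_p\ge0$ and $\sum_p2^pc_p<\infty$. We include the field in the mixture by setting $c_1=h^2$ and $\xi(s)=\sum_{p\ge1}c_ps^p$. Throughout, we assume that
\begin{equation}\label{ass}
\mbox{$\xi$ is not a monomial, and $c_p>0$ for some $p\ge3$.}
\end{equation}
The model is \emph{symmetric} if $\xi$ is even. In that case we identify $\sigma$ with $-\sigma$ when counting points and put $\bar R=|R|$. Otherwise $\bar R=R$. The maximizer $\sigma^*$ of $H_N$ is almost surely unique.

By Chen-Sen \cite{CS} and Jagannath-Tobasco \cite{JT},
$$
\ME:=\lim_{N\to\infty}\frac{H_N(\sigma^*)}{N}=\min_\nu\frac12\Bigl(\int_0^1\xi'\,d\nu+\int_0^1\frac{ds}{\nu([s,1])}\Bigr),
$$
where $\nu(ds)=\gamma(s)1_{[0,1)}(s)ds+\Delta\delta_1(ds)$ with $\Delta>0$ and $\gamma\ge0$ nondecreasing and right-continuous. The minimizer $\nu_P$ is unique. Its density $\gamma_P$ defines the Parisi measure at zero temperature by $\rho_P([0,s])=\gamma_P(s)$. Put $\Gamma=\operatorname{supp}\rho_P\cup\{1\}$ and $s_P=\min\Gamma$.

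\subsection{Two limit theorems}

For $E\geq 0$, let
$$
\LL(E)=\{\sigma\in S_N:H_N(\sigma)\ge H_N(\sigma^*)-E\}.
$$
Auffinger and Chen \cite[Theorems 1 and 2]{AC} proved for even interactions that every $u\in\Gamma$ is approximately the overlap of two points of $\LL(\eta N)$, for any fixed $\eta>0$. Huang and Sellke \cite[Corollary 1.7]{HS} extended this to all mixtures and to ultrametric trees of such points. Their result covers a set $T\supseteq\Gamma$, recalled in Section \ref{sec2}, which can be strictly larger than $\Gamma$. Both results allow an energy loss $\eta N$. We work with a loss of order one.

\subsubsection{The Parisi measure as a density of excitations}

For $A\subset[-1,1]$, define the gap
$$
G_N(A)=H_N(\sigma^*)-\sup\{H_N(\sigma):\bar R(\sigma,\sigma^*)\in A\}.
$$

\begin{theorem}\label{thm1}
Let $A_1,\ldots,A_k\subset[-1,1]$ be disjoint Borel sets with $1\notin\overline{A_i}$ and $\rho_P(\partial A_i)=0$. For any $e_1,\ldots,e_k>0$ and any sequence $1\le E_N=o(N)$,
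$$
\lim_{N\to\infty}\frac1{E_N}\log\p\bigl(G_N(A_i)>e_iE_N\mbox{ for all }i\le k\bigr)=-\sum_{i=1}^ke_i\,\rho_P(A_i).
$$
In particular, $G_N(A_1),\ldots,G_N(A_k)$ converge in law to independent exponential variables with rates $\rho_P(A_1),\ldots,\rho_P(A_k)$, where rate zero means the value $+\infty$.
\end{theorem}

It follows that $\Gamma$ is exactly the set of overlaps attained at bounded cost.

\begin{corollary}\label{cor}
Let $u\in[-1,1]$.
\begin{itemize}
\item[$(i)$] If $u\in\Gamma$, then for any $\varepsilon>0$ there is $K$ such that for all $N\geq 1$ and $0\le E\le N$,
$$
\p\bigl(\exists\,\sigma\in\LL(E):|\bar R(\sigma,\sigma^*)-u|<\varepsilon\bigr)\ge1-Ke^{-E/K}.
$$
\item[$(ii)$] If $u\notin\Gamma$, then there is $\varepsilon>0$ such that for every fixed $E$,
$$
\lim_{N\to\infty}\p\bigl(\exists\,\sigma,\sigma'\in\LL(E):|\bar R(\sigma,\sigma')-u|<\varepsilon\bigr)=0.
$$
\end{itemize}
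\end{corollary}

The choice $E=\eta N$ in $(i)$ recovers Theorems 1 and 2$(i)$ of \cite{AC} under \eqref{ass}, with one of the two points equal to the maximizer. By $(ii)$, the overlaps in $T\setminus\Gamma$ are absent at bounded cost.

\subsubsection{The extremal process}

For $q<1$, call $\sigma$ a \emph{$q$-peak} if it maximizes $H_N$ on the cap $\{\bar R(\cdot,\sigma)\ge q\}$. List the $q$-peaks as $\sigma^1=\sigma^*,\sigma^2,\ldots$ in decreasing order of energy, and put $Y_i=H_N(\sigma^1)-H_N(\sigma^i)$.

\begin{theorem}\label{thm2}
Let $q\in(s_P,1)$ with $\rho_P(\{q\})=0$. Then $(Y_i)_{i\geq 1}$ and $(\bar R(\sigma^i,\sigma^j))_{i,j\geq 1}$ converge jointly in finite-dimensional distributions. In the limit, for every $\beta>\gamma_P(q)$, the weights $e^{-\beta Y_i}/\sum_je^{-\beta Y_j}$ and the overlaps are those of the Ruelle probability cascade with overlap distribution
\begin{equation}\label{zeta}
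\zeta=\frac1\beta\,\rho_P|_{[0,q]}+\Bigl(1-\frac{\gamma_P(q)}\beta\Bigr)\delta_1.
\end{equation}
In particular, $(Y_i)$ converges to $(x_1-x_i)$, where $x_1>x_2>\cdots$ is a Poisson process of intensity $e^{-\gamma_P(q)x}dx$.
\end{theorem}

\subsubsection{Ideas of the proof}

Seen from a local maximum $n$, the function $tR(\cdot,n)^p$ is a Cameron-Martin shift of $H_N$ whenever $c_p>0$, and it changes probabilities by an explicit factor. In a generic model these shifts span all functions of the overlap. In general they do not, so we use shifts that depend on the disorder. They are built from the ancestors of $n$, which are points inside the ball that record where other near maxima branch off from $n$.

We never compute the Jacobian of such a shift. Instead, we run the shift up to size $\varepsilon N$ in both directions and compare the outcome with an upper bound that comes from the log-concavity of the Kac-Rice integrand. This determines the Jacobian, which can then be used for shifts of order one.

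The construction of ancestors draws on earlier work. Building them layer by layer, with uniform concentration, is due to Subag \cite{S2} and Huang-Sellke \cite{HS}. The analysis of a band under a conditioned law appears in \cite{HS} for 1RSB models. The Kac-Rice formula along a chain is due to Dembo-Subag \cite{DS}, who treat generic models with finite RSB at positive temperature. The gradient at a near maximum is identified as in Sellke \cite{Se}.

\subsection{Levels of replica symmetry breaking}

If $\rho_P=0$, every gap in Theorem \ref{thm1} diverges. If $\operatorname{supp}\rho_P=\{0\}$, the highest peaks are asymptotically orthogonal and their gaps are those of a Poisson process. In the full RSB example of \cite{AC}, where $\xi''(1)>\xi'(1)$ and $1/\sqrt{\xi''}$ is concave, we get for $s_P<q<1$ and $x>0$,
$$
\lim_{N\to\infty}\p\bigl(G_N([-1,q])>x\bigr)=\exp\Bigl(-\frac{x\,\xi'''(q)}{2\xi''(q)^{3/2}}\Bigr).
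$$

\begin{remark}\rm
Condition \eqref{ass} excludes two families. For the pure $p$-spin model without field, Subag and Zeitouni \cite{SZ} proved that the extremal process is Poisson, building on \cite{S1}. This is the closest earlier result on the scale considered here. For quadratic $\xi$, one has $\rho_P=0$. Mixtures close to a pure one were studied on the exponential scale in \cite{BSZ}. At positive temperature, Aronow and Lopatto \cite{AL} identified the overlap array of non-generic even Ising models by a different method.
\end{remark}

\begin{remark}\rm
Our results concern energy differences and macroscopic distances. They do not give the law of $H_N(\sigma^*)$ itself, and they do not resolve local maxima at distance $o(\sqrt N)$ from one another.
\end{remark}

\section{The Crisanti-Sommers and Kac-Rice formulas}\label{sec2}

We write $H$ for $H_N$ and identify it with its coefficients. It extends to the ball $\mathbb B=\{R(x,x)\le v_0\}$, where $v_0>1$ is fixed and close to $1$. The constants $C,c$ do not depend on $N$. An event is \emph{exponentially likely} if its probability is at least $1-e^{-cN}$ for large $N$.

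We use the following standard bounds without comment (see \cite{BSZ,Se}). It is exponentially likely that the $k$-th derivative of $H$ has norm at most $CN^{1-k/2}$ on $\mathbb B$ for $k\le3$; we then call $H$ \emph{regular}. For any $\varepsilon>0$ and large $P$, it is exponentially likely that the terms of degree above $P$ sum to at most $\varepsilon N$ in absolute value. Almost surely, distinct local maxima have distinct heights.

By rotation invariance, we may write the field as $h\la\bu,\sigma\ra$ with $\bu$ uniform on $S_N$. We also use the \emph{Gaussian model}, in which $\bu$ is a standard Gaussian vector and $X_{N,1}=h\la\bu,\cdot\ra$. There $H$ is centered with covariance $N\xi(R)$.

\subsection{The maximum energy on a band}

For $0\le r<v\le v_0$ and $z\ge0$, put
\begin{equation}\label{G}
\G(z;r,v)=\min_d\frac12\Bigl(z\,d(r)+\int_r^v\Bigl(\xi''d+\frac1d\Bigr)\Bigr),\qquad \G(z;r,r)=0,
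\end{equation}
where $d$ is positive, continuous, concave and nonincreasing on $[r,v]$. Let $\phi_d$ solve $\phi_d''=d^{-2}-\xi''$ with $\phi_d(v)=\phi_d'(v)=0$. After rescaling, \cite[Theorems 1 and 2]{CS} read as follows.

\begin{theorem}\label{thmCS}
Let $\chi(x)=\xi(r+x)-\xi(r)-\xi'(r)x+zx$. The maximum of the centered Gaussian field with covariance $N\chi(R)$ on $\{R(y,y)=v-r\}$, divided by $N$, converges to $\G(z;r,v)$. The minimizer $d$ in \eqref{G} is unique. It is characterized by three conditions: $\phi_d'(r)=-z$, $\phi_d\ge0$, and $\phi_d=0$ on the support of the measure with distribution function $-d'$.
\end{theorem}

We record three consequences. Note that $\xi''$ is strictly increasing on $[0,v_0]$.
\begin{itemize}
\item[(a)] For $r<q<v$ we have $\G(z;r,v)\ge\G(z;r,q)+\G(0;q,v)$. If $\phi_d(q)=0$, equality holds and the restrictions of $d$ are the two minimizers.
\item[(b)] At a zero $q$ of $\phi_d$ we have $\phi_d'(q)=0$ and $\xi''(q)d(q)^2\le1$. Let $q$ be the least point of the above support, or $v$ if it is empty. Then $d$ is constant on $[r,q]$ and $\phi_d''>0$ on $[r,q)$. So $q$ is the least zero of $\phi_d$, and $q=r$ exactly when $z=0$.
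\item[(c)] By uniqueness and compactness, the minimizer depends continuously on the mixture (compare \cite[Section 4.1]{AC}). The functional is affine in the mixture, so the minimum is differentiable along smooth families of mixtures. Thus $\G$ is continuous, and it is differentiable where $z>0$ and $r<v$. In the Gaussian model, convexity gives $\e X_{N,p}(\sigma^*)/N\to c_p\int ps^{p-1}d\nu_P$ (compare \cite[Remark 2]{CS}).
\end{itemize}

The function $D(s)=\nu_P([s,1])$ is the minimizer for $\ME=\G(c_1;0,1)$. Put $\phi=\phi_D$ and $T=\{\phi=0\}$. Then $\min T=s_P$, this number vanishes exactly when $h=0$, and $D$ is strictly decreasing on $[s_P,1]$. The next fact goes back to \cite{JT}.

\begin{lemma}\label{blocks}
Finitely many points of $T$ divide $[0,1]$ into blocks $[a,b]$ of two kinds: \emph{full blocks}, which lie in $T$ and on which $D=1/\sqrt{\xi''}$, and \emph{gaps}, whose interior misses $T$ and on which $D$ is affine.
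\end{lemma}

\begin{proof}
Let $k=1/\sqrt{\xi''}$. We have $k\ge D$ on $T$, while $k<D$ somewhere in each gap with both ends in $T$. So $k$ is not concave on such a gap, and it is not convex on an interval containing two of them. The sign of $k''$ is that of $3(\xi''')^2-2\xi''\xi''''$, which is analytic near $[0,1]$. Hence there are finitely many gaps.
\end{proof}

Extend $D$ affinely to $[0,v_0]$ and put
$$
Z(v)=\int_0^v\frac1{D^2},\qquad W(v)=\int_0^v\frac1D,\qquad \bar W(v)=\frac12\Bigl(c_1D(0)+\int_0^v\Bigl(\xi''D+\frac1D\Bigr)\Bigr).
$$
On $T$ we have $Z=\xi'$, because $\phi'=Z-\xi'$. Integrating $\int_0^v\phi''D$ by parts twice gives $\bar W=W$ on $T$. By Theorem \ref{thmCS}, for any $\varepsilon>0$ it is exponentially likely that
\begin{equation}\label{ball}
H(x)\le N\bar W(R(x,x))+\varepsilon N\qquad\mbox{for all }x\in\mathbb B.
\end{equation}

\subsection{The landscape seen from a local maximum}

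Fix $n\in S_N$, and let $\nabla_{\rm sp}$ denote differentiation on the sphere. Let $H^\circ$ be $H$ conditioned on $\nabla_{\rm sp}H(n)=0$, and let $\pi$ be the density of $\nabla_{\rm sp}H(n)$ at $0$. In the original model, both are taken conditionally on $\bu$. Let $C_N$ be the area of $S_N$, halved in the symmetric case. Define the measure
$$
\Q(B)=C_N\e\bigl[\pi\det(-\nabla_{\rm sp}^2H^\circ(n));\ \nabla_{\rm sp}^2H^\circ(n)\le0,\ H^\circ\in B\bigr].
$$
The Kac-Rice formula \cite[Theorem 6.4]{AW} gives, for $G\ge0$ invariant under simultaneous rotations,
$$
\e\sum_{\sigma\ \rm local\ max}G(H,\sigma)=\int G(H,n)\,\Q(dH).
$$
This is an identity of measures, so it extends from continuous to measurable $G$.

Let $\mathcal A$ be the space of $\psi\in C^2[-1,1]$ with $\psi(1)=0$, required to be even in the symmetric case. Let $\mathcal A_0$ consist of those that vanish near $\pm1$. We also write $\psi$ for the function $\psi(R(\cdot,n))$. Define
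$$
K(\psi)=\{H:H\le H(n)+\psi\mbox{ on }S_N\},\qquad \lambda(\psi)=-\int_0^1\psi'\,d\nu_P .
$$
For $\psi\in\mathcal A_0$ we have $\lambda(\psi)=\int\psi\,d\rho_P$. The restriction of $\Q$ to $K(0)$ is the law of $H$ given $\sigma^*=n$. For functions $f$ that are critical at $n$, put
$$
J(f)=\det(-\nabla_{\rm sp}^2f(n))1_{\{f\le f(n)\}},\qquad\mbox{and let}\qquad F(\psi)=C_N\e[\pi J(H^\circ-\psi)].
$$
The functional $J$ is log-concave, and $J(f+f_1)\ge J(f)$ if $f_1$ is maximal at $n$. So $F$ is nondecreasing, $F(0)=1$, and
\begin{equation}\label{QF}
\Q(K(\psi))\le F(\psi)\ \mbox{ if }\psi'(1)\le0,\qquad \Q(K(\psi))\ge F(\psi)\ \mbox{ if }\psi'(1)\ge0 .
\end{equation}
In the Gaussian model, $F$ is log-concave by Pr\'ekopa's theorem \cite{Pr}. Also, the law of $H$ given $\sigma^*=n$ has a log-concave density with respect to a Gaussian measure, so it satisfies the Gaussian concentration inequality \cite{L}.

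Let $\psi=\sum_pt_p(1-s^p)$ be a finite sum over degrees with $c_p>0$, where $p=1$ is allowed only in the Gaussian model. For a rotation invariant set $B$, the Cameron-Martin formula gives
\begin{equation}\label{CM}
C_N\e[\pi J(H^\circ-\psi);H^\circ\in B]=\e\Bigl[\exp\sum_p\frac{2t_pX_{N,p}(\sigma^*)-t_p^2}{2Nc_p};\ H-\sum_pt_pR(\cdot,\sigma^*)^p\in B\Bigr].
\end{equation}
Fix $p_*\ge3$ with $c_{p_*}>0$, and let $\psi_*=1-s^{p_*}$. The maximum of $|X_{N,p_*}|$ has mean $O(N)$ and Gaussian tails, so
\begin{equation}\label{crude}
e^{-C|t|}\le F(t\psi_*)\le e^{C|t|}\qquad\mbox{for }|t|\le N.
\end{equation}

\section{Ancestors of near maxima}

For $a\in[0,1]$, let $b_a$ be the odd function with $b_a(s)=s\wedge a-as$ on $[0,1]$. This section proves the geometric input that we need.

\begin{proposition}\label{anc}
For any $\theta>0$ there is $\eta>0$ such that the following is exponentially likely. For all $\sigma,\sigma',\sigma''\in\LL(\eta N)$:
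\begin{itemize}
\item[$(i)$] $\bar R(\sigma,\sigma')$ is within $\theta$ of $T$;
\item[$(ii)$] $\bar R(\sigma',\sigma'')\ge\min(\bar R(\sigma,\sigma'),\bar R(\sigma,\sigma''))-\theta$;
\item[$(iii)$] for each $a\in T$ there is $y\perp\sigma$ with $R(y,y)\le1$, not depending on $\sigma'$, such that $|R(\sigma',y)-b_a(R(\sigma',\sigma))|\le\theta$.
\end{itemize}
\end{proposition}

In the Gaussian model, the event $\bigl||\bu|-\sqrt N\bigr|\le1$ has probability bounded below and is independent of the direction of $\bu$. On it, the two models differ by $O(\sqrt N)$. So we work in the Gaussian model for the whole of this section.

\subsection{All near maxima look alike}

\begin{lemma}\label{hom}
Let $\Theta(H,\sigma)$ be invariant under simultaneous rotations, and suppose that $|\Theta(H,\sigma)-\Theta(H',\sigma)|\le\sup_{\mathbb B}|H-H'|/N$. For any $\varepsilon>0$ there is $\eta>0$ such that it is exponentially likely that $|\Theta(H,\sigma)-\e\Theta(H,\sigma^*)|\le\varepsilon$ for all $\sigma\in\LL(\eta N)$.
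\end{lemma}

\begin{proof}
Let $A$ be the set of $H$ with $|\Theta(H,\sigma^*)-\e\Theta(H,\sigma^*)|>\varepsilon/2$. Concentration under the law given $\sigma^*=n$ yields $\p(A)\le2e^{-c_0\varepsilon^2N}$.

Take $\tau>0$ small and $\eta=\tau^{3/2}$, and let $H''$ be an independent copy of $H$. It is exponentially likely that $H$ is regular, that $H(\sigma^*)\ge N(\ME-\eta)$, and that
\begin{equation}\label{noise}
\sup_{\mathbb B}|H''|\le CN,\qquad \max_{S_N}\Bigl(H+\sqrt{\tfrac{\eta}{1-\eta}}\,H''\Bigr)\le N(\ME+C\eta)
\end{equation}
hold with conditional probability at least $3/4$ given $H$. Let $B$ be the set of such $H$ for which some $\sigma\in\LL(\eta N)$ violates the conclusion. For $H\in B$ and this $\sigma$, put
$$
H'=\sqrt{1-\eta}\,\bigl(H+\tau N\xi(R(\cdot,\sigma))\bigr)+\sqrt\eta\,H''.
$$
With conditional probability at least $1/2$, both \eqref{noise} and $H''(\sigma)\ge-\eta N$ hold. Comparing values at $\sigma$ and at the maximizer $\sigma'$ of $H'$ then gives $\xi(R(\sigma',\sigma))\ge\xi(1)-C\sqrt\tau$. So $\sigma'$ is close to $\sigma$, up to sign in the symmetric case. By invariance and regularity, $|\Theta(H',\sigma')-\Theta(H,\sigma)|<\varepsilon/2$ for small $\tau$, and hence $H'\in A$.

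Relative to $\sqrt\eta H''$, the added term has squared Cameron-Martin norm at most $\sqrt\tau\,\xi(1)N$. By the Cauchy-Schwarz inequality,
$$
\p\bigl(\sqrt{1-\eta}\,H+\sqrt\eta\,H''\in A\,\big|\,H\bigr)\ge\tfrac14e^{-\sqrt\tau\xi(1)N}\qquad\mbox{on }B.
$$
Therefore $\p(B)\le4e^{\sqrt\tau\xi(1)N}\p(A)$, which is exponentially small for small $\tau$.
\end{proof}

\subsection{Chains}

Fix a grid $0=q_0<\cdots<q_k=1$ that contains the ends of all blocks, has no point inside a gap, and has steps at most $\delta$ in full blocks. Let $\bar D$ be the linear interpolation of $D$ on this grid. A \emph{chain} is a sequence $m_0,\ldots,m_k$ with $R(m_i,m_j)=q_i\wedge q_j$. Let $m(s)$ be its linear interpolation, with $m(q_i)=m_i$, and let $V_j$ be the span of $m_1,\ldots,m_j$.

For $x\in V_j$, put $f(s)=R(x,m(s))$ and $r=R(x,x)=\int_0^{q_j}(f')^2$. Define
$$
M=c_1D(0)f'(0)+\int_0^{q_j}\bar D\,\xi''(f)(f')^2,\qquad
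\kappa=\sum_{i\le j}\frac{\bigl(\xi'(f(q_i))-\xi'(f(q_{i-1}))\bigr)^2}{Z(q_i)-Z(q_{i-1})},
$$
where $\xi'(f(q_0))$ is read as $0$. For $r\le v\le v_0$, set
$$
U_j(x,v)=M+\G(\xi'(r)-\kappa;r,v).
$$
The chain is \emph{$\varepsilon$-good} if, for all $1\leq j\leq k$ and all such $x,v$,
\begin{equation}\label{good}
\Bigl|\frac1N\max\{H(x+y):y\perp V_j,\ R(y,y)=v-r\}-U_j(x,v)\Bigr|\le\varepsilon .
\end{equation}

\begin{lemma}\label{chain}
For any $\varepsilon>0$ and all small $\delta$, there is $\eta>0$ such that it is exponentially likely that every point of $\LL(\eta N)$ is the end $m_k$ of an $\varepsilon$-good chain.
\end{lemma}

\begin{proof}
The infimum of those $\varepsilon$ for which $\sigma$ ends an $\varepsilon$-good chain is a function $\Theta(H,\sigma)$ as in Lemma \ref{hom}. So it suffices to find, with probability tending to one, a single $\varepsilon$-good chain with $H(m_k)=N\ME+o(N)$. We take the greedy chain, in which $m_i$ maximizes $H$ given $m_1,\ldots,m_{i-1}$. In particular, $\nabla H(m_i)\in V_i$.

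{\bf Step 1: Typical values.} We claim that $H(m_i)=NW(q_i)+o(N)$ in probability. The upper bound is \eqref{ball}, and the case $i=1$ is Theorem \ref{thmCS}. For $i\ge2$, the function $y\mapsto H(m_{i-1}+y)$ on $V_{i-1}^\perp$ has no linear term. For a deterministic chain, its part of degree at least two is a model without field, with limiting maximum $\G(0;q_{i-1},q_i)=W(q_i)-W(q_{i-1})$.

By \cite[Corollary 1.7]{HS}, for any $l$ and $\theta>0$, it is exponentially likely that a model without field has $l$ points within $\theta N$ of its maximum whose pairwise overlaps are at most $\theta$ in absolute value. The maximum of the average energy over $l$-tuples with such overlaps concentrates with variance $O(N(1/l+\theta))$. Hence a lower deviation of order $N$ of the maximum has probability below $e^{-KN}$ for every $K$. A union bound over a net of chains proves the claim.

By \eqref{ball}, the point $m_i$ nearly maximizes $H(x)-N\bar W(R(x,x))$ on $\mathbb B$. Therefore
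\begin{equation}\label{grad}
\nabla H(m_i)=\bigl(\xi''(q_i)D(q_i)+1/D(q_i)\bigr)m_i+o(\sqrt N).
\end{equation}
Uniformly in $x\in\mathbb B$, the empirical spectrum of $\nabla^2H(x)$ approaches the semicircle law of variance $\xi''(R(x,x))$. This follows from concentration at speed $N^2$ \cite{GZ} and a net. Since $\xi''D^2\le1$ on $T$, the logarithmic potential of the semicircle law and \eqref{grad} bound the absolute value of the Hessian determinant of the $i$-th maximization by
\begin{equation}\label{det}
\exp N\bigl(\tfrac12\xi''(q_i)D(q_i)^2-\log D(q_i)+o(1)\bigr).
\end{equation}

{\bf Step 2: A tilt.} Write $a=q_{i-1}$, $b=q_i$, $w=b-a$, $\gamma=(D(a)-D(b))/w$ and $\chi(x)=\xi(a+x)-\xi(a)-Z(a)x$. Put
$$
\ell_i=\int_a^b\bar D\,(H\circ m)''+1_{\{i=1\}}D(0)(H\circ m)'(0),\qquad L_i=1+\log\frac{D(a)}{D(b)}+\xi''(b)D(b)^2 .
$$
The relations
$$
\frac{\chi'(w)}w=\frac1{D(a)D(b)},\qquad \gamma\chi(w)+D(b)\chi'(w)=W(b)-W(a),\qquad \gamma(W(b)-W(a))=\log\frac{D(a)}{D(b)}
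$$
are exact on gaps and hold up to $O(w^2)$ in full blocks. Below, $\approx$ allows such errors and a term $o(1)$. The errors sum to $O(\delta)$.

For the greedy chain, integration by parts and \eqref{grad} give
$$
\ell_i/N\approx\gamma(W(b)-W(a))+1+\xi''(b)D(b)^2\approx L_i .
$$
For a deterministic chain, the covariance of $H\circ m$ on $[a,b]$ is $N\xi(a+(s-a)(t-a)/w)$, so
$$
\operatorname{Var}(\ell_i)/N=\gamma^2\chi(w)+2\gamma D(b)\chi'(w)+D(b)^2\bigl(\xi''(b)+\chi'(w)/w\bigr)\approx L_i .
$$
Take coordinates along the increments of the chain. Then $\ell_i$ involves only monomials whose last variable is the $i$-th, with degree at least two in it if $i\geq2$. The conditions $\nabla H(m_i)\in V_i$ involve only monomials that are linear in their last variable, which is not the first. So the $\ell_i$ are independent of each other and of these conditions.

{\bf Step 3: First moment.} Fix $j$. Apply the Kac-Rice formula successively to $m_1,\ldots,m_j$, counting chains of critical points that have the typical values above. At step $i$, the area of the sphere times the density of the gradient is $(ew/\chi'(w))^{N/2}e^{o(N)}$. Together with \eqref{det}, this gives the exponent $\approx NL_i/2$.

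Bound the indicator that $\ell=\sum_{i\le j}\ell_i$ is typical by $\exp(\ell-N\sum_{i\le j}L_i+O(\delta)N)$. Since $\log\e e^{\ell}=N\sum_{i\le j}L_i/2+O(\delta)N$, the exponents cancel. So the probability that the greedy chain is typical, $H$ is regular and \eqref{good} fails at level $j$ is at most
$$
e^{C\delta N}\,\tilde\p\bigl(H\mbox{ is regular and \eqref{good} fails at level }j\bigr).
$$
Here $\tilde\p$ refers to a deterministic chain. It is the Gaussian law conditioned on $\nabla H(m_i)\in V_i$ for $i\le j$ and tilted by $e^\ell$.

Under $\tilde\p$, expand $H(x+y)$ by degree in $y\perp V_j$. The constant term has mean $\operatorname{Cov}(\ell,H(x))=NM$. Before conditioning, each coordinate of the gradient orthogonal to $V_j$ is a field on $V_j$ with covariance $\xi'(R)$. After conditioning, its variance at $x$ is $\xi'(r)-\kappa$. The terms of higher degree are unaffected. By Theorem \ref{thmCS}, the maximum in \eqref{good} has mean $NU_j(x,v)+o(N)$. Gaussian concentration and a finite net in $(x,v)$ bound the $\tilde\p$-probability by $e^{-c\varepsilon^2N}$, with $c$ independent of $\delta$. Take $\delta$ small.
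\end{proof}

\subsection{The equality case}

The next lemma is deterministic.

\begin{lemma}\label{eq}
Consider a sequence of grids with $\delta\to0$, each with a chain and a point $\sigma$ with $R(\sigma,\sigma)\le1$. Let $x_j$ be the projection of $\sigma$ on $V_j$. Suppose that, uniformly in $j,x,v$,
\begin{equation}\label{hyp}
U_j(x,v)\le\bar W(v)+o(1),\qquad U_j(x_j,1)\ge W(1)-o(1).
\end{equation}
Then along a subsequence, $f(s)=R(\sigma,m(s))$ converges uniformly to $s\wedge c$ for some $c\in T$, or in the symmetric case to $-(s\wedge c)$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which $f$ converges uniformly and $(f')^2ds$ converges weakly on each block. We write $f$ also for the limit, and we change the sign of $\sigma$ freely in the symmetric case. We prove by induction over the ends $a$ of blocks that $f=s\wedge c$ on $[0,a]$ and that, at level $a$,
$$
(r,\kappa,M)\to(c,Z(c),W(c)),
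$$
where $c\le a$, and $c\in T$ unless $a=0$. Let $[a,b]$ be the next block. We shall use that for $s,x\geq 0$,
\begin{equation}\label{CSI}
y^2\le sx\quad\mbox{implies}\quad\xi''(y)^2\le\xi''(s)\xi''(x).
\end{equation}
If $s,x>0$, equality forces $y^2=sx$. It also forces $s=x$ unless $\xi''$ is a monomial.

{\bf Case 1: $[a,b]$ is full.} Let $\mu$ be the limit of $(f')^2ds$ on $[a,b]$, and put $r=c+\mu([a,b])$. Let $s(x)$, $c<x<r$, be the generalized inverse of $c+\mu([a,\cdot])$, and put $A(x)=\xi''(f(s(x)))D(s(x))$. Since $D^{-2}=\xi''$ on $[a,b]$, the limits at level $b$ are
$$
M=W(c)+\int_c^rA,\qquad \kappa=\xi'(c)+\int_c^rA^2 .
$$
The Cauchy-Schwarz inequality gives $f(s(x))^2\le s(x)x$, so $A^2\le\xi''$ by \eqref{CSI}. Using $d=D$ in \eqref{G}, the second bound in \eqref{hyp} yields
$$
0\le-\frac12\int_c^r\Bigl((\xi''-A^2)(D-D(r))+\frac{(1-AD)^2}D\Bigr).
$$
Thus $A=1/D$ and $A^2=\xi''$ almost everywhere on $(c,r)$. The function $\xi''$ is not a monomial, because $1/\sqrt{\xi''}$ is concave on $[a,b]$. Hence $s(x)=x=|f(x)|$ on $(c,r)$.

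So either $r=c$, or $c=a$ and $|f|=s\wedge r$ on $[a,b]$ with $r\leq b$. A negative sign requires $a=0$ and $\xi''(-s)=\xi''(s)$, which is the symmetric case. The induction hypothesis holds at $b$ with $r$ in place of $c$.

{\bf Case 2: $[a,b]$ is a gap.} Put $w=b-a$, $\gamma=(D(a)-D(b))/w$, $t=f(b)-f(a)$, and now $\chi(t)=\xi(c+t)-\xi(c)-Z(c)t$. The limit of $U_j$ at level $b$ is
\begin{gather*}
U(t,v)=W(c)+\gamma\chi(t)+\frac{t}{w}D(b)\chi'(t)+\G(z;r,v),\\
r=c+\frac{t^2}w,\qquad z=\xi'(r)-Z(c)-\frac{D(a)D(b)}w\chi'(t)^2 .
\end{gather*}
By \eqref{hyp}, $U(t',v)\le\bar W(v)$ for all admissible $(t',v)$, with equality at $(t,1)$. We must show that $t=0$ and $c\in T$, or else that $c=a$ and $t=w$.

Suppose first that $z=0$, and put $\alpha=t/w$. If $a>0$, this says that
$$
\Bigl(\alpha\int_0^w\xi''(c+\alpha x)dx\Bigr)^2=\alpha^2\int_0^w\xi''(a+x)dx\int_0^w\xi''(c+\alpha^2x)dx .
$$
By \eqref{CSI}, either $\alpha=0$, or $(c+\alpha x)^2=(a+x)(c+\alpha^2x)$ for all $x$. The latter gives $c=a$ and $\alpha=1$.

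If $a=0$, then $\xi'(\alpha b)^2=\xi'(b)\xi'(\alpha^2b)$, so $\alpha^{p-1}$ is the same for all $p$ with $c_p>0$. By \eqref{ass}, either $\alpha=1$, or $\alpha=0=h$, or $\alpha=-1$ and all degrees have the same parity. If $\alpha=-1$ and they are odd, then $U(t,1)=W(1)-2W(b)$, which is impossible. If they are even, the model is symmetric.

It remains to rule out $z>0$. In this case $r<1$. Otherwise $U(t,v)\ge W(1)+\sqrt{z(v-1)}>\bar W(v)$ for $v$ slightly above $1$. Let $d$ be the minimizer for $\G(z;r,1)$, let $q>r$ be the least zero of $\phi_d$, and let $d_0$ be the value of $d$ on $[r,q]$. By (a),
$$
W(1)=U(t,q)+\G(0;q,1)\le\bar W(q)+\bigl(\bar W(1)-\bar W(q)\bigr).
$$
Hence $U(t,q)=\bar W(q)$. If $q<1$, uniqueness also gives $d=D$ on $[q,1]$. In either case $q\in T$.

Thus $U-\bar W$ has an interior maximum at $(t,q)$. By (c), we may compute its derivatives there with $d\equiv d_0$ frozen in \eqref{G}. The derivative in $v$ gives $\xi''(q)d_0+1/d_0=\xi''(q)D(q)+1/D(q)$, so $d_0=D(q)$ by (b). The derivative in $t$ gives
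$$
\bigl(t-D(a)D(q)\chi'(t)\bigr)\bigl(1-D(b)D(q)\xi''(c+t)\bigr)=0 .
$$
Since $(c+t)^2\le br<bq$, the second factor is positive by \eqref{CSI} and (b). So the first factor vanishes. Combining this with $\phi_d'(r)=-z$, which reads $q-r=d_0^2(z+\xi'(q)-\xi'(r))$, we obtain
\begin{equation}\label{stat}
t=D(a)D(q)\chi'(t),\qquad \int_c^q\Bigl(1-\frac{D(q)^2}{D^2}\Bigr)=\frac{\gamma t^2}{D(a)} .
\end{equation}
We show that \eqref{stat} is incompatible with $r<q$.

If $c\notin T$, then $a=c=\gamma=0$ and $b=s_P$. The second equation gives $q=b$, and then $|t|<b$. The function $t-D(0)^2\xi'(t)$ is strictly increasing on $[-b,b]$ and vanishes at $b$. This contradicts the first equation.

If $c\in T$, then $\gamma>0$, and $t\ne0$ because $z>0$. Suppose that $|t|\le q-c$. Monotonicity of $\xi''$ and concavity of $D$ give
$$
\frac1{D(a)D(q)}=\frac{\chi'(t)}t\le\frac{Z(q)-Z(c)}{q-c}\le\frac1{D(c)D(q)} .
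$$
This forces $c=a$ and $|t|=q-a$. As $q\in T$, we get $|t|\ge w$ and so $r\ge q$, a contradiction. Suppose instead that $|t|>q-c$. Then $t^2/w<|t|$, so $|t|<w$ and $q<b$. On $[c,q]$ we thus have $|D'|\le\gamma$, and $D\ge D(a)$ because $q\in T$ implies $q\le a$. The integral in \eqref{stat} is then at most
$$
\int_c^q\frac{2\gamma(q-s)}{D(a)}ds=\frac{\gamma(q-c)^2}{D(a)}<\frac{\gamma t^2}{D(a)},
$$
again a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{anc}]
Work on the events of Lemma \ref{chain} and \eqref{ball}. In this proof, $o(1)$ refers to $\varepsilon,\delta,\eta\to0$. Let $m$ be a good chain ending at $\sigma$. By \eqref{good} and \eqref{ball}, the bounds \eqref{hyp} hold for this chain and the point $\sigma'$. Lemma \ref{eq} gives $R(\sigma',m(s))=\pm(s\wedge c)+o(1)$ with $c\in T$. Taking $s=1$ proves $(i)$, and $y=m(a)-a\sigma$ proves $(iii)$.

For $(ii)$, let $a$ be a grid point within $o(1)$ of the minimum. By $(i)$ we may assume $a>0$. Let $m'$ and $m''$ be good chains ending at $\sigma'$ and $\sigma''$. By \eqref{good}, $H(m(a))/N=W(a)+o(1)$. So the point $m(a)$ satisfies $U_j(x_j,a)\ge W(a)-o(1)$ relative to $m''$, and hence satisfies \eqref{hyp} by (a).

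Since $|R(m(a),\sigma'')|=a+o(1)$, Lemma \ref{eq} gives $|R(m(a),m''(a))|=a+o(1)$. Thus $m''(a)=\pm m(a)+o(1)\sqrt N$, and $|R(\sigma',m''(a))|=a+o(1)$. Lemma \ref{eq} for $\sigma'$ and $m''$ now gives $\bar R(\sigma',\sigma'')\ge a-o(1)$.
\end{proof}

\section{Control of the landscape at all scales below $N$}

We return to the original model. The aim of this section is the following estimate.

\begin{theorem}\label{key}
There is a constant $C_1$ with the following property. For any $\psi\in\mathcal A_0$ and $\delta\in(0,1/2)$ there is $\eta>0$ such that, for large $N$ and $1\le|t|\le\eta N$,
$$
e^{t\lambda(\psi)-C_1\delta|t|}\le\Q\bigl(K(t\psi-\delta|t|\psi_*)\bigr)\le\Q(K(t\psi))\le e^{t\lambda(\psi)+C_1\delta|t|}.
$$
\end{theorem}

It rests on the existence of a shift that adds $t\psi$ to the landscape near its maximum.

\begin{proposition}\label{shift}
There is a constant $C_0$ with the following property. For any $\psi\in\mathcal A_0$ and $\delta>0$ there exist $\eta,\eta',c,C>0$ and, for large $N$, a set $\mathcal O\subset K(\eta N\psi_*)$ and injective maps $\Phi_t$, $|t|\le\eta N$, such that:
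\begin{itemize}
\item[$(i)$] $\Q(K(\eta N\psi_*)\setminus\mathcal O)\le e^{-cN}$.
\item[$(ii)$] For $H\in\mathcal O$ we have $\Phi_tH=H+tV$ up to an additive constant, where $V$ depends on $H$, $|V|\le C$, and $|V-\psi|\le\delta\psi_*$ on $\LL(\eta'N)$. If also $H\in K(\psi_1)$ with $\psi_1\in\mathcal A$ and $|\psi_1|\le\eta N\psi_*$, then $\Phi_tH\in K(\psi_1+t\psi+\delta|t|\psi_*)$.
\item[$(iii)$] For $B\subset\mathcal O$, we have $e^{-C_0\delta|t|}\Q(B)\le e^{-t\lambda(\psi)}\Q(\Phi_tB)\le e^{C_0\delta|t|}\Q(B)$.
\end{itemize}
\end{proposition}

\begin{proof}[\bf Proof of Theorem \ref{key}]
Let $|t|/N$ be small enough that $K(t\psi)\subset K(\eta N\psi_*)$. By $(ii)$,
$$
\Phi_t\bigl(\mathcal O\cap K(-2\delta|t|\psi_*)\bigr)\subset K(t\psi-\delta|t|\psi_*),\qquad \Phi_{-t}\bigl(\mathcal O\cap K(t\psi)\bigr)\subset K(\delta|t|\psi_*).
$$
Apply $(iii)$, \eqref{QF} and \eqref{crude}. The error $e^{-cN}$ from $(i)$ is negligible when $|t|/N$ is small.
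\end{proof}

\subsection{An upper bound at the exponential scale}

\begin{lemma}\label{upper}
For every $\psi\in\mathcal A$, $\limsup_{N\to\infty}N^{-1}\log F(N\psi)\le\lambda(\psi)$.
\end{lemma}

\begin{proof}
Let $\psi_\sharp=1-s^2$ in the symmetric case and $\psi_\sharp=1-s$ otherwise.

First we pass to the Gaussian model. Suppose $h>0$, and let $\xi_0(s)=\xi(s)-c_1s$. Replacing $h$ by $h'$ adds to $H^\circ$ the function
$$
(h'-h)\Bigl(\la\bu,\sigma\ra-\la\bu^\perp,\sigma\ra\frac{\xi_0'(R(\sigma,n))}{\xi_0'(1)}\Bigr),
$$
where $\bu^\perp$ is the part of $\bu$ orthogonal to $n$. This function differs from its value at $n$ by at most $C|h'-h|N\psi_\sharp$. If $|h'-h|\le N^{-2}$, then $\pi$ changes by a factor $1+o(1)$. The Gaussian model is a mixture over $h'$ that gives this window polynomial probability. So $F(N\psi)$ is at most $N^C$ times the value of $F(N\psi+\psi_\sharp)$ in the Gaussian model. As $F$ is monotone, it suffices to treat that model.

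Next, let $\tilde H=H+\sqrt\varepsilon X$, where $X$ is independent with mixture $\sum_p4^{-p}s^p$. The sum runs over even $p$ in the symmetric case and over all $p\ge1$ otherwise. Under the conditioning $\nabla_{\rm sp}\tilde H(n)=0$,
$$
\tilde H=H^\circ+\sqrt\varepsilon\Bigl(X(\sigma)-\la\nabla_{\rm sp}X(n),\sigma\ra\frac{\xi'(R(\sigma,n))}{\xi'(1)}\Bigr),
$$
with $X$ independent of $H^\circ$. The bracket is critical at $n$, and it is even in the symmetric case. With probability at least $1/2$, it differs from its value at $n$ by at most $CN\psi_\sharp$. Also $\tilde\pi\ge e^{-C\varepsilon N}\pi$. Hence
$$
F(N\psi)\le2e^{C\varepsilon N}\tilde F\bigl(N(\psi+C\sqrt\varepsilon\,\psi_\sharp)\bigr).
$$
Since $\tilde\nu_P\to\nu_P$ as $\varepsilon\to0$, it suffices to treat $\tilde H$. By approximation in $C^1$ and monotonicity, we may take $\psi=\sum_pt_p(1-s^p)$ to be a polynomial. The function $s\mapsto\log\tilde F(sN\psi)$ is concave and vanishes at $0$, so it lies below its tangent there. By \eqref{CM} and (c),
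$$
\log\tilde F(N\psi)\le\sum_p\frac{t_p}{\tilde c_p}\,\e\tilde X_{N,p}(\sigma^*)=-N\int\psi'\,d\tilde\nu_P+o(N).\qedhere
$$
\end{proof}

\subsection{Proof of Proposition \ref{shift}}

\begin{proof}[\bf Proof]
Write $p=p_*$.

{\bf Step 1: Approximation on $T$.} If $h=0$, choose by \eqref{ass} two degrees $p'\ne p''$ present in $\xi$. Let $\psi_0$ be the multiple of $(1-s^{p'})/p'-(1-s^{p''})/p''$ with $\psi_0(0)=\psi(0)$. If $h>0$, then $0\notin T$ and we put $\psi_0=0$. In both cases, $\psi-\psi_0$ is $O((1-s)^2)$ near $1$ and vanishes at $0$ if $0\in T$.

With $x(s)=(s/(1-s))^p$, we have
$$
b_a(s)^p=(1-a)^p(1-s)^p\min(x(s),x(a)),\qquad 0\le a,s<1 .
$$
Cut off $\psi-\psi_0$ near $1$, divide it by $(1-s)^p$, and interpolate linearly in the variable $x$ with knots in $T$. This gives finitely many $a_i\in T$ and $\alpha_i\in\mathbb R$ with
\begin{equation}\label{approx}
\Bigl|\psi(s)-\psi_0(s)-\sum_i\alpha_ib_{a_i}(s)^p\Bigr|\le\frac\delta4(1-s)\qquad\mbox{for }s\in T.
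\end{equation}

{\bf Step 2: Lipschitz ancestors.} Take $\theta>0$ small. Let $2\eta_0$ be the corresponding constant of Proposition \ref{anc}, and put $\eta_1=\eta_0/4$ and $\eta'=\theta\eta_1/2$. Let $H^P$ be the part of $H$ of degree at most $P$. It is determined by a finite-dimensional vector $g$, consisting of $\bu$ and the Gaussian coefficients. Let $\mathcal O_1$ be the set of $H\in K(\eta N\psi_*)$ for which Proposition \ref{anc} holds on $\LL(\eta_0N)$ and $|H-H^P|\le\eta'N/2$. Choose $P\geq p,p',p''$ so large that the last bound is exponentially likely.

A change of $H$ by at most $\eta N$ changes energy differences by at most $2\eta N$. So \eqref{CM} and the Cauchy-Schwarz inequality give
$$
\Q(K(\eta N\psi_*)\setminus\mathcal O_1)\le e^{C\eta N-cN},
$$
with $c$ independent of small $\eta$. On $\mathcal O_1$ we have $n\in\LL(2\eta N)$.

Fix $a=a_i$. For $y\perp n$ with $R(y,y)\le1$, put
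$$
\Pi(y,g)=\max_{\sigma\in S_N}\Bigl(|R(\sigma,y)-b_a(R(\sigma,n))|-\theta-\frac{\max_{S_N}H^P-H^P(\sigma)}{\eta_1N}\Bigr)_+ .
$$
Let $y(g)$ minimize the strongly convex function $R(y,y)+\Pi(y,g)/\theta$. On $\mathcal O_1$, the vector from Proposition \ref{anc}$(iii)$ has $\Pi=0$, so $\Pi(y(g),g)\le\theta$. Hence $|R(\sigma,y(g))-b_a(R(\sigma,n))|\le3\theta$ on $\LL(\eta'N)$.

Strong convexity gives $|y(g)-y(g')|^2\le C\sqrt N|g-g'|$ for all $g,g'$. Therefore $|y(g)-y(g')|\le\theta\sqrt N+L|g-g'|$ for a constant $L$. On a maximal $(\theta\sqrt N/L)$-separated set, $y$ is thus $2L$-Lipschitz. Extend it from that set by Kirszbraun's theorem and project onto the ball. We obtain a $2L$-Lipschitz map $y_i(g)\perp n$ with $R(y_i,y_i)\le1$ and $|y_i-y|\le4\theta\sqrt N$. Define
$$
V(\sigma)=\psi_0(R(\sigma,n))+\sum_i\alpha_iR(\sigma,y_i(g))^p .
$$

Since $p\ge3$ and $y_i\perp n$, we have $|V-\psi|\le C(1-\bar R(\cdot,n))^{3/2}$, with $C$ independent of $\theta$. This is at most $\delta\psi_*$ when $\bar R(\cdot,n)\ge1-\tau$, for some $\tau>0$ independent of $\theta$. On the rest of $\LL(\eta'N)$, the bound $|V-\psi|\le\delta\psi_*$ holds on $\mathcal O_1$ by \eqref{approx} and Proposition \ref{anc}$(i)$, once $\theta$ is small. Points outside $\LL(\eta'N)$ lie at least $(\eta'-2\eta)N$ below $H(n)$. So the assertions of $(ii)$ hold on $\mathcal O_1$, even for $|t|\le\varepsilon N$, provided $\eta\le\varepsilon$ and $\varepsilon$ is small.

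{\bf Step 3: Change of variables.} Up to an additive constant, $NV$ is the Hamiltonian with coefficient vector $v(g)$, a linear combination of the tensors $N^{(1-p)/2}y_i^{\otimes p}$ and, if $h=0$, of $N^{(1-l)/2}n^{\otimes l}$ for $l=p',p''$. We have $|v|\le C\sqrt N$, the map $v$ is $C$-Lipschitz, and its derivative has rank at most $CN$. Let $\Phi_t$ send $g$ to $g+tv(g)/N$. It is bi-Lipschitz for $|t|\le\varepsilon N$.

The spherical gradient and Hessian of $V$ vanish at $n$. So $\Phi_t$ preserves $\bu$, the constraint $\nabla_{\rm sp}H(n)=0$, and the determinant in the definition of $\Q$. Given $\bu$ and the terms of degree above $P$, the constraint defines an affine space on which $H^\circ$ has density proportional to $e^{-|g|^2/2}$. Taking the divergence along this space, we obtain
\begin{equation}\label{jac}
\Q(\Phi_tB)=\int_B\exp\bigl(t\Lambda+O(t^2/N)\bigr)d\Q,\qquad \Lambda=\frac{\operatorname{div}v-\la g,v\ra}N .
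\end{equation}

{\bf Step 4: The value of $\Lambda$.} Put $C_0=\lambda(\psi_*)+2$. Let $B_\pm$ be the subset of $\mathcal O_1$ on which $\pm(\Lambda-\lambda(\psi))>(C_0-1)\delta$. For $t=\pm\varepsilon N$, Step 2 gives
$$
\Phi_tB_\pm\subset K\bigl(t\psi+(\delta\varepsilon+\eta)N\psi_*\bigr).
$$
By \eqref{jac}, \eqref{QF} and Lemma \ref{upper},
$$
\Q(B_\pm)\le\exp N\bigl(-\delta\varepsilon+C\varepsilon^2+\eta\lambda(\psi_*)+o(1)\bigr).
$$
Choose $\varepsilon$ small and then $\eta$ much smaller. Then $\mathcal O=\mathcal O_1\setminus(B_+\cup B_-)$ satisfies $(i)$, and \eqref{jac} gives $(iii)$.
\end{proof}

\section{Establishing the extremal process}

\subsection{Proof of Theorem \ref{thm1} and Corollary \ref{cor}}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
For nonnegative $\psi\in\mathcal A_0$ and $E>0$,
\begin{equation}\label{void}
\Q(K(-E\psi))=\p\bigl(H(\sigma)\le H(\sigma^*)-E\psi(R(\sigma,\sigma^*))\mbox{ for all }\sigma\bigr).
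\end{equation}
By Theorem \ref{key}, the logarithm of this probability at $E=E_N$ is $-E_N(\int\psi\,d\rho_P+o(1))$. By Proposition \ref{anc}$(i)$, overlaps $\bar R<-1/2$ can be ignored up to probability $e^{-cN}$. On the remaining range of $\bar R$, bound $\sum_ie_i1_{A_i}$ from above and below by nonnegative functions in $\mathcal A_0$, the upper bound being strict on $\bigcup_i\overline{A_i}$. Since $\rho_P(\partial A_i)=0$, their $\rho_P$-integrals can be made arbitrarily close to $\sum_ie_i\rho_P(A_i)$.
\end{proof}

To handle pairs that do not contain the maximizer, we need the following lemma.

\begin{lemma}\label{count}
Fix $E>0$.
\begin{itemize}
\item[$(i)$] Let $q\in(0,1)$. On an exponentially likely event, the number of $q$-peaks in $\LL(E)$ has expectation at most $e^{E\gamma_P(q)}+o(1)$.
\item[$(ii)$] Let $A\subset[-1,1)$ be compact with $\rho_P(A)=0$. For any $\varepsilon>0$, there is a neighborhood $A'$ of $A$ such that
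$$
\limsup_{N\to\infty}\p\bigl(\exists\,\sigma,\sigma'\in\LL(E):\bar R(\sigma,\sigma')\in A'\bigr)\le\varepsilon .
$$
\end{itemize}
\end{lemma}

\begin{proof}
We work on the event that all overlaps $\bar R$ in $\LL(E)$ exceed $-1/2$. Choose $\psi\in\mathcal A_0$ with $0\le\psi\le E$, equal to $E$ where $-1/2\le\bar R\le q$, and vanishing on $[q+\tau,1]$. If $n\in\LL(E)$ is a $q$-peak, then $H\in K(\psi)$. Theorem \ref{key} and $\tau\to0$ give $(i)$.

For $(ii)$, fix $q\in(0,1)$ with $q>\max A$. Let $X'$ be an independent copy of $\sum_{p\geq2}X_{N,p}$. Adding $N^{-1/2}X'$ to $H$ has the same effect in law as multiplying that sum by $\sqrt{1+1/N}$, so
$$
\e\max(H+N^{-1/2}X')-\e\max H\le C .
$$
Given $H$, the conditional expectation of this increase is nonnegative. By Sudakov's inequality, it is at least $c\sqrt{\log l}-E$ if $\LL(E)$ contains $l$ points with pairwise overlaps $\bar R\in[-1/2,q]$. So for large $l$, there are no such $l$ points except with probability $\varepsilon/2$.

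Start from $\sigma\in\LL(E)$. As long as the current point is not a $q$-peak, move to the highest point of its cap. Points that are two or more steps apart have overlap below $q$. Hence a $q$-peak $n\in\LL(E)$ is reached in at most $2l$ steps. By Proposition \ref{anc}$(ii)$, $\bar R(n,\sigma)\ge q-o(1)$. If $\bar R(\sigma,\sigma')\in A'$ and $\sup A'<q$, the same proposition gives $\bar R(n,\sigma')=\bar R(\sigma,\sigma')+o(1)$.

Take a nonnegative $\tilde\psi\in\mathcal A_0$ that equals $2E+1$ where $\bar R\ge-1/2$ is near $\overline{A'}$. Then $H\in K(\psi)\setminus K(\psi-\tilde\psi)$. By Theorem \ref{key}, the $\Q$-measure of this set tends to $e^{\lambda(\psi)}(1-e^{-\lambda(\tilde\psi)})$. Since $\rho_P(A)=0$, we can choose $A'$ and $\tilde\psi$ so that this is below $\varepsilon/2$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
Part $(i)$ is trivial for $u=1$. Otherwise choose $\psi\in\mathcal A_0$ with $0\le\psi\le1$ and $\int\psi\,d\rho_P>0$, supported where $|\bar R-u|<\varepsilon$. If the event in $(i)$ fails, then the event in \eqref{void} holds. Theorem \ref{key} gives the bound for $1\le E\le\eta N$ and large $N$. The remaining cases follow by monotonicity in $E$ and by enlarging $K$. Part $(ii)$ follows from Lemma \ref{count}$(ii)$.
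\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

\begin{proof}[\bf Proof]
Fix $\beta>\gamma_P(q)$, and put $Y_i=\infty$ if there are fewer than $i$ peaks. Pass to a subsequence along which the gaps and overlaps converge in law, and denote the limit by $(Y_i),(Q_{ij})$. By Lemma \ref{count}$(i)$, $\e\#\{i:Y_i<E\}\le e^{\gamma_P(q)E}$. So the weights $w_i=e^{-\beta Y_i}/\sum_je^{-\beta Y_j}$ are well defined.

On the indices with $w_i>0$, Proposition \ref{anc} and Lemma \ref{count}$(ii)$ show that $Q$ is ultrametric, with $0\le Q_{ij}<q$ for $i\ne j$. In particular, it is a Gram matrix. Let $\la\cdot\ra$ denote the average over independent indices $i_1,i_2,\ldots$ with law $w$, and write $Q^{ll'}=Q_{i_li_{l'}}$.

Let $f\ge0$ be a continuous function of $(Q^{ll'})_{l,l'\le k}$, and let $\psi\in\mathcal A_0$ vanish on $[q,1]$. We claim that
\begin{equation}\label{inv}
\e\la f\ra\ge e^{\lambda(\psi)}\,\e\Bigl\la\frac{f\exp\bigl(\beta\sum_{l=2}^k\psi(Q^{1l})\bigr)}{\bigl(\sum_jw_j\exp\beta\psi(Q_{i_1j})\bigr)^k}\Bigr\ra .
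\end{equation}

To prove this, fix $E$. At finite $N$, define weights on the peaks using a continuous cutoff of $e^{-\beta x}$ that equals it for $x\le E$ and vanishes for $x\ge E+1$. Let $G(H,\sigma^i)$ be the contribution of $i_1=i$ to the resulting average of $f$. Let $G^\psi(H,\sigma^i)$ be the same quantity computed after raising each peak $\sigma^j$ by $\psi(R(\sigma^i,\sigma^j))$. Both are set to zero at points that are not $q$-peaks. Only peaks in $\LL(E')$ contribute, where $E'=E+2\|\psi\|_\infty+2$.

Let $\Omega$ be the event that $\LL(E')$ contains at most $l$ peaks, that none of its overlaps $\bar R$ lies within $\tau$ of $q$, and that Proposition \ref{anc} holds with some $\theta<\tau$. By Lemma \ref{count}, its probability is close to one for suitable $l$ and $\tau$. On $\Omega$, the relation $\bar R>q$ is an equivalence on $\LL(E')$. The peaks are the maxima of its classes, and the overlap between two given classes is constant up to $2\theta$.

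Choose $\psi_1\in\mathcal A_0$ with $0\le\psi_1\le E'$, equal to $E'$ where $-1/2\le\bar R\le q-\tau$, and vanishing on $[q,1]$. If $H\in\Omega$ and $n\in\LL(E')$ is a peak, then $H\in K(\psi_1)$. By Theorem \ref{key} and Proposition \ref{shift}$(i)$, after discarding a set of $\Q$-measure $O(\delta)+o(1)$, we also have $H\in\mathcal O\cap K(\psi_1-\delta\psi_*)$.

For such $H$, Proposition \ref{shift}$(ii)$ shows that $n$ is still a $q$-peak of $\Phi_1H$. The peaks of $\Phi_1H$ within $E+1$ of its maximum are its maxima on the same classes. Up to a common constant, the maximum on the class of $\sigma^j$ has risen by $\psi(R(n,\sigma^j))+O(\delta+\theta)$. Hence $G(\Phi_1H,n)-G^\psi(H,n)$ tends to zero uniformly as $\delta,\theta\to0$, with $l$ fixed. By Proposition \ref{shift}$(iii)$ and the Kac-Rice formula,
$$
\e\sum_iG(H,\sigma^i)\ge e^{\lambda(\psi)}\,\e\Bigl[1_\Omega\sum_iG^\psi(H,\sigma^i)\Bigr]-o(1),
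$$
where the error vanishes as $N\to\infty$ and then $\delta,\theta\to0$. Let the probability of $\Omega$ tend to one, and then let $E\to\infty$. Fatou's lemma gives \eqref{inv}.

Replace $\psi$ by $t\psi$ in \eqref{inv}. Equality holds at $t=0$, so the derivative of the right-hand side vanishes there:
$$
k\,\e\la f\psi(Q^{1,k+1})\ra=\e\la f\ra\int\psi\,d\zeta+\sum_{l=2}^k\e\la f\psi(Q^{1l})\ra ,
$$
with $\zeta$ as in \eqref{zeta}. This identity is trivial for constant $\psi$, and the overlaps lie in $[0,q)\cup\{1\}$. So it holds for all bounded measurable $\psi$. These are the Ghirlanda-Guerra identities, and $k=1$ shows that $Q^{12}$ has law $\zeta$.

A Gram array satisfying these identities has the law of the overlap array of the Ruelle cascade with the same $\zeta$ \cite[Chapter 2]{Pa}. The weights of its atoms have the Poisson-Dirichlet law with parameter $\gamma_P(q)/\beta$, so they are positive and distinct. By the law of large numbers, the array determines the ranked weights and the overlaps of the atoms. Since $Y_i=\beta^{-1}\log(w_1/w_i)$, the subsequential limit is unique and has the stated form.
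\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AL} P. M. Aronow and P. Lopatto. Overlap structure of mixed even $p$-spin models. arXiv:2609.17442.
\bibitem{AC} A. Auffinger and W.-K. Chen. On the energy landscape of spherical spin glasses. \emph{Adv. Math.} 330 (2018). arXiv:1702.08906.
\bibitem{AW} J.-M. Aza\"is and M. Wschebor. \emph{Level Sets and Extrema of Random Processes and Fields}. Wiley, 2009.
\bibitem{BSZ} G. Ben Arous, E. Subag and O. Zeitouni. Geometry and temperature chaos in mixed spherical spin glasses at low temperature: the perturbative regime. \emph{Comm. Pure Appl. Math.} 73 (2020).
\bibitem{CS} W.-K. Chen and A. Sen. Parisi formula, disorder chaos and fluctuation for the ground state energy in the spherical mixed $p$-spin models. \emph{Comm. Math. Phys.} 350 (2017).
\bibitem{DS} A. Dembo and E. Subag. Disordered Gibbs measures and Gaussian conditioning. arXiv:2409.19453.
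\bibitem{FP} S. Franz and G. Parisi. Non trivial overlap distributions at zero temperature. \emph{Eur. Phys. J. B} 18 (2000).
\bibitem{GZ} A. Guionnet and O. Zeitouni. Concentration of the spectral measure for large matrices. \emph{Electron. Commun. Probab.} 5 (2000).
\bibitem{HS} B. Huang and M. Sellke. A constructive proof of the spherical Parisi formula. arXiv:2311.15495.
\bibitem{JT} A. Jagannath and I. Tobasco. Low temperature asymptotics of spherical mean field spin glasses. \emph{Comm. Math. Phys.} 352 (2017).
\bibitem{L} M. Ledoux. \emph{The Concentration of Measure Phenomenon}. Amer. Math. Soc., 2001.
\bibitem{MPV} M. M\'ezard, G. Parisi and M. A. Virasoro. \emph{Spin Glass Theory and Beyond}. World Scientific, 1987.
\bibitem{Pa} D. Panchenko. \emph{The Sherrington-Kirkpatrick Model}. Springer, 2013.
\bibitem{Pr} A. Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34 (1973).
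\bibitem{Se} M. Sellke. On marginal stability in low temperature spherical spin glasses. arXiv:2409.15728.
\bibitem{S1} E. Subag. The complexity of spherical $p$-spin models: a second moment approach. \emph{Ann. Probab.} 45 (2017).
\bibitem{S2} E. Subag. Free energy landscapes in spherical spin glasses. arXiv:1804.10576.
\bibitem{SZ} E. Subag and O. Zeitouni. The extremal process of critical points of the pure $p$-spin spherical spin glass model. \emph{Probab. Theory Related Fields} 168 (2017).
\end{thebibliography}

\end{document}
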